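\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Sp}{\mathcal S}
\newcommand{\la}{\lessapprox}

\title[The sharp range for cubical forms]{The sharp range of exponents for singular Brascamp-Lieb forms with cubical structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all projections and all Lebesgue exponents for which singular Brascamp-Lieb forms with cubical structure are bounded. In every dimension $m$ and for every non-degenerate projection, all H\"older tuples with $1<p_j<\infty$ are allowed, where earlier work needed $p_j>2^{m-1}$. The bounds hold for H\"older continuous kernels and extend to maximal truncations. The proof combines symmetrization with a John-Nirenberg inequality based on grid norms.
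\end{abstract}

\maketitle

\section{Introduction}

Fix $m\ge2$. We write points of $\R^{2m}$ as $z=(x,y)$ and put $z_i^0=x_i$, $z_i^1=y_i$. Each corner $j$ of the cube $\C=\{0,1\}^m$ defines a projection $\Pi_jz=(z_1^{j(1)},\dots,z_m^{j(m)})$. We study the inequality
\begin{equation}\label{sbl}
\Big|p.v.\int_{\R^{2m}}\prod_{j\in\C}F_j(\Pi_jz)K(\Pi z)\,dz\Big|\le C\prod_{j\in\C}\|F_j\|_{p_j},
\end{equation}
whose left-hand side is known as a singular Brascamp-Lieb form with cubical structure. Here $\Pi:\R^{2m}\to\R^m$ is a linear surjection, the $F_j$ are smooth with compact support, and the integral is the action of the distribution $K\circ\Pi$.

We call $K$ a Calder\'on-Zygmund kernel of exponent $\gamma\in(0,1)$ if $\|\widehat K\|_\infty\le1$ and, away from the origin, $K$ is a function with
\[
|K(v)|\le|v|^{-m},\qquad |K(v)-K(v')|\le|v-v'|^\gamma|v|^{-m-\gamma}\quad(|v-v'|\le|v|/2).
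\]
Up to a constant factor, this includes all kernels that satisfy the symbol estimates to order $m+1$. As in \cite{DST}, a square matrix is $\Delta$-regular if its norm and the reciprocal of the modulus of its determinant are at most $\Delta$.

Our main result is the following.

\begin{theorem}\label{main}
Let $\Delta>1$ and $0<\gamma<1$. Let $1\le p_j\le\infty$ satisfy
\begin{gather}
\sum_{j\in\C}\frac1{p_j}=1,\label{holder}\\
\sum_{j:\,j(i)=\tau}\frac1{p_j}<1\qquad(1\le i\le m,\ \tau=0,1).\label{face}
\end{gather}
Then there is $C$ such that \eqref{sbl} holds for all Calder\'on-Zygmund kernels of exponent $\gamma$ and all $\Pi$ for which every $\Pi_j\Pi^T$ is $\Delta$-regular.
\end{theorem}

Condition \eqref{face} says that the corners with finite exponent do not all lie in one face of the cube. It is automatic when all exponents are finite. Theorem \ref{sharp} below shows that \eqref{holder}, \eqref{face} and the invertibility of $\Pi_j\Pi^T$ are necessary.

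Durcik and Thiele \cite{DT} proved \eqref{sbl} for $p_j=2^m$ and asked for the optimal range. The closest earlier work is that of Durcik, Slav\'ikov\'a and Thiele \cite{DST}, who reached $p_j>2^{m-1}$ under symbol estimates of order $2^{6m}$. They showed that no smaller common threshold is possible and left the sharp range open.

The subject originates in the case $\Pi(x,y)=x-y$. For $m=2$ see \cite{Ko}, \cite{Be} and \cite{Du}, for a three-dimensional twisted paraproduct see \cite{DFR}, and for dyadic models see \cite{St}. The related triangular Hilbert transform was recently bounded by matrix trace inequalities in \cite{OA} and \cite{LLWW}. Like the latter paper, we rely on a local estimate with a power of the density close to one. We obtain it without matrices, for the full cube and arbitrary $\Pi$.

Theorem \ref{main} comes with a pointwise strengthening. We denote the corner $(0,\dots,0)$ by $0$.

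\begin{theorem}\label{maximal}
Under the assumptions of Theorem \ref{main}, suppose $p_0<\infty$. Then
\[
\Big\|\sup_{t>0}\Big|\int_{|\Pi(x,y)|>t}\prod_{j\ne0}F_j(\Pi_j(x,y))K(\Pi(x,y))\,dy\Big|\,\Big\|_{L^{p_0'}(dx)}\le C\prod_{j\neq0}\|F_j\|_{p_j}.
\]
\end{theorem}

We reduce both theorems to a local bound for model forms. A dyadic cube $Q$ of side length $2^{-k}$ has generation $k(Q)=k$. We write $Q_k(x)$ for the cube of generation $k$ containing $x$, and $\E_Q$ for the average over $Q$.

Let $J$ be a $2m\times m$ matrix such that all $A_j:=\Pi_jJ$ are $\Delta$-regular, and put
\[
[\Phi,\kappa]_t=\int_{\R^m}\int_{\R^{2m}}\Phi(Jp+tu)\kappa(u)\,du\,dp .
\]
Fix a real radial $\psi\in C_c^\infty(\R^{2m})$ with $\widehat\psi(0)=0$ and $\widehat\psi\ne0$ in a punctured neighborhood of $0$. Let $D=2^r$ with an integer $r\ge0$, and let $\kappa_k$ be real functions with $|\kappa_k(u)|\le D^{-2m}1_{|u|\le D}$. An \emph{entry} is a sequence $(F_{j,k})_{k\in\Z}$ of real, bounded, compactly supported functions on $\R^m$, only finitely many of them non-zero. It is \emph{normalized} if $\sum_k|F_{j,k+1}-F_{j,k}|\le2$ pointwise, which implies $|F_{j,k}|\le1$. The model form is
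\[
\Lambda=\sum_k[\Phi_k,\psi*\kappa_k]_{2^{-k}},\qquad\Phi_k=\prod_{j\in\C}F_{j,k}\circ\Pi_j .
\]

\begin{theorem}\label{local}
Let $\Delta>1$ and $\epsilon>0$. There is $C$ such that the following holds. Let the entries be normalized and vanish for $k<r$. If, for some $j_0$, all $F_{j_0,k}$ are supported in a subset $E$ of a dyadic unit cube, then
\begin{equation}\label{e:local}
|\Lambda|\le CD^\epsilon|E|^{1-\epsilon}.
\end{equation}
Suppose in addition that $j_0=0$ and that $F_{j,k}=H_j\chi_{j,k}$ for $j\ne0$. Here $|H_j|\le1$, the $\chi_{j,k}$ are indicators forming a normalized entry, and $\chi_{j,k}$ is constant in each $y$-variable on dyadic intervals of generation $k$. Suppose that, for some $j_1\ne0$ and $0<\beta\le1$, every average of $|F_{j_1,k}|$ in its $y$-variables over a dyadic cube of generation $k$ is at most $\beta$. Then \eqref{e:local} holds with the additional factor $\beta^{2^{-m}-\epsilon}$.
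\end{theorem}

Symmetrization by the Cauchy-Schwarz inequality makes copies of a sparse function, and this loses a power of $|E|$ in general. Nothing is lost if that function is a product of suitably pseudorandom factors. The next theorem says that it suffices to test on such products.

In that theorem and in Sections \ref{S:local} and \ref{S:jn}, all objects depend on an integer $N$ that tends to infinity along some sequence. A quantity is \emph{polynomial} if it is $O(N^a)$ for some $a$, and \emph{negligible} if it is $O(N^{-a})$ for every $a$. We write $X\la Y$ if $X=O(N^\epsilon Y)$ for every $\epsilon>0$. A non-negative function on a probability space is \emph{tame} if, for each $\epsilon>0$, it exceeds $N^\epsilon$ only on a set of negligible measure. For polynomially bounded functions this means that all moments are $\la1$. An estimate valid for every $N$-dependent choice of some object is uniform in that choice, because one can make the worst choice for each $N$.

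Let $V$ be a finite set and $Q\subset\R^V$ a dyadic cube. For $\emptyset\ne e\subseteq V$ and a function $f\ge0$ of $x_e=(x_i)_{i\in e}$, the grid norm is
\[
\|f\|_{s,Q}=\Big(\E\prod_{\iota\in\{1,\dots,s\}^e}f\big((x_i^{\iota(i)})_{i\in e}\big)\Big)^{s^{-|e|}},
\]
where the $x_i^1,\dots,x_i^s$ are independent and uniform on the $i$-th side of $Q$. H\"older's inequality, applied to one index at a time, shows that this norm increases with the number of copies of each variable and obeys the triangle inequality. Its $s^{|e|}$-th power is convex in the distribution of each $x_i$. That power is therefore at most its average over any partition of $Q$ into dyadic cubes.

Fix a last generation $L$, which may depend on $N$ arbitrarily. A \emph{system} on $Q_0$ is a sequence $\phi=(\phi_k)_{k(Q_0)\le k\le L}$ of non-negative functions, constant on cubes of generation $L$, whose size
\[
\sup_{x\in Q_0}\sum_k\sup_{Q_k(x)}\phi_k
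\]
is polynomial. Its \emph{tail} is $\Sigma_k=\sum_{l\ge k}\phi_l$. A \emph{weight} on $e$ is the tail $f=(f_k)$ of a system in the variables $x_e$. It is \emph{regular} if $\sup_Q\|f_{k(Q)}\|_{s,Q}\la1$ for every $s$. The constant $1$ is a regular weight. Put $\langle\phi,g\rangle_Q=\E_Q\sum_{k\ge k(Q)}\phi_kg_k$. We say that $\phi$ \emph{passes the test} if
\begin{equation}\label{test}
\Big\langle\phi,\prod_{\emptyset\ne e\subseteq V}f_e\Big\rangle_Q\la1
\end{equation}
for all dyadic $Q\subseteq Q_0$ and all regular weights $f_e$ on $Q$. It passes the \emph{proper} test if this holds whenever $f_V=1$.

\begin{theorem}\label{jn}
If a system on $Q_0$ passes the test, then $\sum_k\phi_k$ is tame.
\end{theorem}

If $\phi_k$ is constant on cubes of generation $k$, this is a weak form of the John-Nirenberg inequality. Grid norms and the method of sifting are due to Kelley, Lovett and Meka \cite{KLM}, see also \cite{KL}. For two variables and a single generation, our argument is a dual form of sifting.

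The analytic input is the symmetrization of \cite{Ko}, \cite{DT} and \cite{DST}, which we need in a form that leaves the boundary terms unevaluated. A \emph{folding} is a map $\sigma:I\to\{0,1\}$ with $I\subseteq\{1,\dots,m\}$. Let $j^\sigma$ be the corner that agrees with $\sigma$ on $I$ and with $j$ elsewhere. Put $\Phi_{\sigma,k}=\prod_jF_{j^\sigma,k}\circ\Pi_j$. Define $[\cdot,\cdot]_{\sigma,t}$ with the matrix $J_\sigma$ determined by $\Pi_jJ_\sigma=A_{j^\sigma}$.

\begin{theorem}\label{symm}
Suppose that for all foldings $\sigma$ and all $u\in\R^{2m}$
\begin{equation}\label{bdry}
\sum_k\big[\,|\Phi_{\sigma,k+1}-\Phi_{\sigma,k}|,1_{u+[0,1]^{2m}}\big]_{\sigma,2^{-k}}\le B(1+|u|/D)^{1/2}.
\end{equation}
Then $|\Lambda|\le CB$, where $C$ depends only on $m$ and $\Delta$.
\end{theorem}

The last theorem is the converse of Theorem \ref{main}.

\begin{theorem}\label{sharp}
Let $\Pi$ be a surjection and $1\le p_j\le\infty$. Suppose that \eqref{sbl} holds for the Dirac mass and for the Riesz kernels $v_i|v|^{-m-1}$. Then \eqref{holder} and \eqref{face} hold, and every $\Pi_j\Pi^T$ is invertible.
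\end{theorem}

The example for \eqref{face} adapts the one in \cite{DST} to general $\Pi$. We do not determine the sharp range for the sparse bounds of \cite{DST}, and our constants are not explicit.

Section \ref{S:global} derives Theorems \ref{main} and \ref{maximal} from Theorem \ref{local}. Section \ref{S:local} derives Theorem \ref{local} from Theorems \ref{jn} and \ref{symm}, which are proved in Sections \ref{S:jn} and \ref{S:symm}. Section \ref{S:sharp} contains the examples.

\section{Proof of Theorems \ref{main} and \ref{maximal}}\label{S:global}

Implicit constants may depend on $m$, $\Delta$, $\gamma$, the exponents and a small $\epsilon>0$. We may assume that $K$ and the $F_j$ are real. Exchanging some $x_i$ with $y_i$, we may assume $p_0<\infty$.

Write $\Pi(x,y)=P(y-Ax)$ and $Jp=(p,Ap)$. The determinants of the $\Pi_j\Pi^T$ are $\pm\det P$ times the principal minors of $A$, and the determinants of the $A_j$ are these same minors. So all $A_j$ are $\Delta$-regular after enlarging $\Delta$.

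Let $f_t=t^{-m}f(\cdot/t)$ and let $\Pi_*$ denote push-forward. Choose a real radial $\theta$ such that $\widehat\theta$ is smooth, is supported in a small annulus, and satisfies $\sum_k\widehat\theta(2^{-k}\eta)=1$ for $\eta\neq0$. Then $\theta=\Pi_*\psi*\tilde\psi$ with a Schwartz function $\tilde\psi$ of mean zero. The kernel conditions give $|\tilde\psi*K_t(v)|\lesssim(1+|v|)^{-m-\gamma}$ for all $t$. Cutting into dyadic annuli, we can write
\[
\tilde\psi*K_{2^k}=C\sum_{D=1,2,4,\dots}D^{-\gamma}\,\Pi_*\kappa_{k,D},\qquad|\kappa_{k,D}|\le D^{-2m}1_{|u|\le D}.
\]
We have $K=\sum_k(\theta*K_{2^k})_{2^{-k}}$ and $\int\Phi(z)(\Pi_*\kappa)_t(\Pi z)\,dz=|\det P|^{-1}[\Phi,\kappa]_t$. Thus Theorem \ref{main} follows from
\begin{equation}\label{goal}
|\Lambda|\lesssim D^{\gamma/2}\prod_j\|F_j\|_{p_j}
\end{equation}
for the entries $F_{0,k}=F_01_{k\le n(\cdot)}$ and $F_{j,k}=F_j$, $j\ne0$, restricted to $|k|\le L$. The bound is to be uniform in $L$ and in the measurable function $n$.

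By duality, \eqref{goal} also bounds the maximal operator formed with the kernels $\sum_{k\le n}K*\theta_{2^{-k}}$. For $t\sim2^{-n}$, such a kernel differs from $K1_{|v|>t}$ by $O(t^{-m}(1+|v|/t)^{-m-\gamma})$. Let $M_j$ be the Hardy-Littlewood maximal operator in the $y$-variables of the corner $j$. By H\"older's inequality the difference contributes at most
\[
C\prod_{j\ne0}\big(M_j(|F_j|^{p_j/p_0'})(A_jx)\big)^{p_0'/p_j},
\]
where a factor with $p_j=\infty$ means $\|F_j\|_\infty$. Since $p_0'>1$, Theorem \ref{maximal} follows as well.

Let $\mathcal J=\{j:p_j<\infty\}$. Condition \eqref{face} depends only on $\mathcal J$. We use restricted type interpolation \cite[Chapter 3]{Th}: if a multilinear form is bounded by $C\prod|E_j|^{1/p_j}$ whenever $|F_j|\le1_{E_j}$, for all tuples in an open set of finite H\"older exponents, then it satisfies the strong bounds in that set. We may therefore assume $|F_j|\le1_{E_j}$ with $0<|E_j|<\infty$ for $j\in\mathcal J$, and $|F_j|\le1$ otherwise.

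Let $M$ be the full maximal operator. For $j\in\mathcal J$ put
\[
\mathfrak m_j(x)=\max(M1_{E_j},M_j1_{E_j})(A_jx),
\]
omitting $M_0$. Let $\delta=(\delta_j)_{j\in\mathcal J}$ be a tuple of powers of two in $(0,1]$, with minimum $\delta_-$ and maximum $\delta_+$. Let $\mathcal Q_\delta$ consist of the dyadic cubes $Q$ with $|k(Q)+r|\le L$ and
\[
\delta_j/2<\sup_{Q'\supseteq Q}\E_{Q'}\mathfrak m_j\le\delta_j\qquad(j\in\mathcal J),
\]
where $Q'$ is dyadic. By the maximal theorem in $L^{1+\epsilon}$, the maximal cubes of $\mathcal Q_\delta$ have total measure
\begin{equation}\label{tops}
\lesssim\min_j\delta_j^{-1-\epsilon}|E_j|\le\delta_+^{-\alpha}\delta_-^{\alpha-1-\epsilon}\prod_{j\in\mathcal J}|E_j|^{1/p_j},\qquad\alpha=\min_{j\in\mathcal J}\frac1{p_j}.
\end{equation}
For such a cube $Q$, let $\Lambda_Q$ arise from $\Lambda$ by restricting $F_{0,k}$ to those $x\in Q$ with $Q_{k-r}(x)\in\mathcal Q_\delta$. For each $x$ these $k$ form an interval, so the entry is still normalized. The form $\Lambda$ is the sum of all $\Lambda_Q$. We claim that, with $c=c(m)>0$,
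\begin{equation}\label{two}
|\Lambda_Q|\lesssim|Q|\min\big(D^\epsilon\delta_-^{1-\epsilon},\,D^{3m}\delta_+^{1+c}\big).
\end{equation}

Translate by a vector in the range of $J$ and dilate, so that $Q=[0,1)^m$ and $k\ge r$. Only the values of $F_j$ in a ball of bounded radius around $A_jQ$ matter. There $E_j$ has measure $\lesssim\inf_Q\mathfrak m_j\le\delta_j$. So \eqref{e:local} gives the first bound in \eqref{two}.

For the second bound let $\beta=\delta_+^{1/(2m)}$. For $j\in\mathcal J\setminus\{0\}$, let $\chi_{j,k}$ be the indicator of the set where all dyadic averages of $1_{E_j}$ in the $y$-variables, of generations $r,\dots,k$, are at most $\beta$. Split $F_j=F_j\chi_{j,k}+F_j(1-\chi_{j,k})$ and expand. By the second part of Theorem \ref{local}, each term that contains some $F_j\chi_{j,k}$ is $\lesssim D^\epsilon\beta^{2^{-m}-\epsilon}\delta_+^{1-\epsilon}$, which is acceptable.

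In the remaining term, let $X$ be the set of $x$ for which some integral in $y$ is non-zero at a generation $k$ with $Q_{k-r}(x)\in\mathcal Q_\delta$. Partition $Q$ into maximal dyadic cubes $Q'$ that are not in $\mathcal Q_\delta$. On each of them $\E_{Q'}\mathfrak m_j\le2^m\delta_+$. Given $i$, condition \eqref{face} provides $j\in\mathcal J$ with $j(i)=1$. Let $x\in X\cap Q'$, with generation $k$. Then $Q'\subset Q_{k-r}(x)$, and $\chi_{j,k}$ vanishes at a point within $CD2^{-k}$ of $A_jx$ that has the same $x$-variables. Hence $\mathfrak m_j\gtrsim\beta D^{-m}$ on the whole segment in $Q'$ through $x$ in direction $i$.

It follows that the projection of $X\cap Q'$ along each direction has relative measure $\lesssim\delta_+D^m/\beta$. The Loomis-Whitney inequality bounds $|X\cap Q'|^{m-1}$ by the product of the measures of these $m$ projections. Thus
\[
|X|\lesssim(\delta_+D^m/\beta)^{m/(m-1)}\le D^{2m}\delta_+^{(2m-1)/(2m-2)}.
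\]
Now \eqref{e:local} with $E=X$ completes the proof of \eqref{two}.

Take the geometric mean of the two bounds in \eqref{two}, with weight $\vartheta\le\alpha/(1+c)$ on the second. By \eqref{tops}, the cubes of a fixed $\delta$ contribute
\[
\lesssim D^{\epsilon+3m\vartheta}\delta_-^{c\vartheta-2\epsilon}\prod_{j\in\mathcal J}|E_j|^{1/p_j}.
\]
Choosing first $\vartheta$ and then $\epsilon$ small, we can sum over $\delta$ and obtain \eqref{goal}.

\section{Proof of Theorem \ref{local}}\label{S:local}

This section uses Theorems \ref{jn} and \ref{symm} and three lemmas placed at its end. By symmetry we may take $j_0=0$, and after a substitution in $p$ we may take $Jp=(p,Ap)$. Let $Q_0$ be the unit cube containing $E$. Since $k\ge r$, we may assume that each entry is supported in a union $\Omega_j$ of boundedly many dyadic unit cubes. In the first part of the theorem put $\beta=1$. Write
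\[
[\Phi_k,\psi*\kappa_k]_{2^{-k}}=C\beta^{2^{-m}}\int_{Q_0}F_{0,k}T_k .
\]
Here $T_k(x)$ is a multiple of the integral of $\prod_{j\ne0}F_{j,k}(\Pi_j(x,Ax+2^{-k}v))$ against a function of $v$ of size $O(D^{-m})$ supported in $|v|\lesssim D$. For large $C$ we have $|T_k|\le1$.

Let $S_n=\sum_{k<n}T_k$. By summation by parts and H\"older's inequality, it suffices to bound $\sup_n|S_n|$ in each $L^q(Q_0)$ by $C_{q,\epsilon}(D/\beta)^\epsilon$. By Fatou's lemma we may replace the $T_k$ by their averages over cubes of an arbitrarily large generation $L$. All sets and functions chosen in the next two subsections are constant on these cubes. The bound follows by integrating the distribution function once we show that $\sup_nS_n$ is tame for all $N$-dependent data with $D/\beta\le N$. The same argument applies to $-S_n$.

\subsection{Freezing: An induction on the number of frozen variables}

Put $\rho_k=\lfloor\max_{n\le k}S_n\rfloor$. It starts at $0$ and increases by at most one in each step. For $k\le k'$ and each $x$,
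\begin{equation}\label{record}
S_n-S_k\ge\rho_{k'}-\rho_k-1\quad\text{for some }n\in[k,k'].
\end{equation}
Let $R\subseteq\{1,\dots,m\}$ have complement $V$. An \emph{$R$-cube} of generation $k$ is a set $\{x_R\}\times Q$, where $Q\subset\R^V$ is dyadic of generation $k$. If $V$ is empty, it is a point together with a generation. For a collection $\Sp$ of $R$-cubes in $Q_0$, let $\Sp(x)$ be the set of generations of those that contain $x$, and let $n_\Sp(x)=\#\{\rho_k(x):k\in\Sp(x)\}$.

\begin{proposition}\label{freeze}
If $\sup_x\#\Sp(x)$ is polynomial, then $n_\Sp$ is tame.
\end{proposition}

Take $V=\emptyset$ and let $\Sp(x)$ consist of the first $N$ generations at which $\rho_k(x)$ increases. Then $n_\Sp=\min(N,\rho_L)$, so the proposition implies the theorem.

We prove it by induction on $|R|$. By the induction hypothesis and a diagonal argument, there is a negligible $\eta>0$ such that the conclusion holds for all collections of $(R\setminus\{i\})$-cubes, $i\in R$, with $\#\Sp(x)\le\eta^{-2}$.

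Let $1\le a\le b\le\sup_x\#\Sp(x)$. The \emph{window} of $x$ is the interval of generations from the $a$-th to the $b$-th element of $\Sp(x)$. It is empty if the former does not exist, and it ends at $L$ if only the latter does not exist. We go through the generations in increasing order. A point is \emph{active} at $k$ if $k$ is in its window and it was not stopped earlier. For each $i\in R$, select the $(R\setminus\{i\})$-cubes of generation $k$ in which the active points have density greater than $\eta$. Stop all active points in the selected cubes, and let $Z_k$ be the set of the remaining active points. Then:
\begin{enumerate}
\item[(Z1)] $Z_k$ is a union of $R$-cubes of generation $k$;
\item[(Z2)] for each $x$, the $k$ with $x\in Z_k$ form an interval;
\item[(Z3)] $Z_k$ has density at most $\eta$ in each $(R\setminus\{i\})$-cube of generation $k$.
\end{enumerate}

Each point is stopped at most once, so for fixed $i$ the selected cubes have total measure at most $\eta^{-1}$. Let $\Sp_i$ collect them for all $a,b$. Then $\#\Sp_i(x)\le\eta^{-2}$ outside a set of negligible measure. Keeping only the first $\lfloor\eta^{-2}\rfloor$ cubes containing each point, we see that $n_{\Sp_i}$ is tame.

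Call $k\in\Sp(x)$ \emph{new} if $\rho_k(x)>\rho_l(x)$ for all smaller $l\in\Sp(x)$. Let $\phi^{ab}_k$ be the indicator of the set of $x\in Z_k$ for which $k$ is new. For fixed $x_R$ this is a system in the variables $x_V$. We show below that
\begin{equation}\label{claim}
\sum_k\phi_k^{ab}\text{ is tame, uniformly in }a,b.
\end{equation}
Then $\ell=1+\max_{a,b}\sum_k\phi_k^{ab}$ is tame too. Divide the new generations of $x$ into consecutive groups of $\ell(x)$ elements. In the window spanned by a complete group, the point $x$ must be stopped. So this window meets some $\Sp_i(x)$. Different groups have disjoint ranges of $\rho$. Hence $n_\Sp\le\ell\,(1+\sum_{i\in R}n_{\Sp_i})$, and the proposition follows. This includes the case $R=\emptyset$, where no point is ever stopped.

\subsection{Testing: A failed test produces a large model form}

Fix $a,b$ and write $\phi=\phi^{ab}$. By Lemma \ref{clean} and Theorem \ref{jn}, claim \eqref{claim} follows if the family of systems indexed by $x_R$ passes the test almost always, in the sense of that lemma. For $V=\emptyset$ Theorem \ref{jn} is a tautology.

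So let uniformly regular weights $f_e$ be given on each $R$-cube $Q$, and let $\epsilon>0$. Adding $1$, we may assume $f_e\ge1$. Put $w_k=\prod_ef_{e,k}$. We must show that the union of the cubes $Q\subseteq Z_{k(Q)}$ with $\langle\phi,w\rangle_Q>N^\epsilon$ has negligible measure. For each $x_R$, Vitali's lemma selects cubes with pairwise disjoint triples that cover a fixed proportion of this union. For $V=\emptyset$ this means one cube for each point. Let $\mathcal B$ be the selected family and $\mu$ its total measure. On $Q\in\mathcal B$ we use the weights of $Q$ and generations $k\ge k(Q)$. Then
\[
N^\epsilon\mu\le\int\sum_k\phi_kw_k .
\]

Let $x\in Q\in\mathcal B$, and let $k_1<k_2<\dots$ be the generations with $\phi_k(x)=1$. Choose $l$ to maximize $lw_{k_l}(x)$. By the harmonic sum, $\sum_k\phi_kw_k\la lw_{k_l}$. By \eqref{record} there is $n\le k_l$ with $S_n-S_{k(Q)}\ge l-2$. Put $G=\lceil\log^2N\rceil$ and
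\[
h_k(x)=w_{k_l}(x)/w_k(x)\quad\text{for }k(Q)+G\le k<n,
\]
with $h_k(x)=0$ in all other cases. Since $w_k$ decreases, $h$ is a normalized entry. By (Z2), $h_k$ is supported in $Z_k$. Since $|T_k|\le1$,
\[
lw_{k_l}\le\sum_kh_kw_kT_k+(G+2)w_{k(Q)}.
\]
Lemma \ref{count} gives $\E_Qw_{k(Q)}\la1$. It remains to show
\begin{equation}\label{weighted}
\Big|\int\sum_kh_kw_kT_k\Big|\la\mu+\text{negligible},
\end{equation}
because this forces $\mu$ to be negligible. The left-hand side is unchanged if we return to the original, unaveraged $T_k$.

\subsection{Boundary terms: The model form is small}

We distribute $w_k$ over the corners, as for weighted box norms (compare \cite{CFZ}). As in \cite{DST}, we localize the functions rather than the kernel.

Call $j$ \emph{frozen} if $j(i)=0$ for all $i\in R$. Then $A_j$ preserves $x_R$. For such $j$, for $Q\in\mathcal B$ and for $k\ge k(Q)+G$, take the union of the $R$-cubes of generation $k$ that have the same $x_R$ as $Q$ and lie within distance $CD2^{-k}$ of $A_j(Z_k\cap Q)$. This set decreases with $k$. It lies in $A_j(2Q)$, because $2^G$ exceeds every power of $N$. Let $\chi'_{j,k}$ be the indicator of the union of these sets over $Q$. By (Z1) and (Z3),
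\begin{equation}\label{rare}
\chi'_{j,k}\text{ has average }O(D^m\eta)\text{ on each $(R\setminus\{i\})$-cube of generation }k.
\end{equation}
Extend the weights of $Q$ by $1$ outside their domains and keep them constant for $k\ge L$. On $A_j(2Q)$ put
\[
w_{j,k}=\prod_{e\subseteq V,\ j|_e=0}f_{e,k}(x_e)^{2^{|e|-|V|}}.
\]
For the other corners put $\chi'_{j,k}=1_{\Omega_j}$ and $w_{j,k}=1$. With $\lambda=\eta^{4^{-m}/2}$, let $\lambda_j=\lambda^{1-2^{|R|}}$ for frozen $j$ and $\lambda_j=\lambda$ otherwise. Set $F_{0,k}=h_k$ and
\[
\tilde F_{j,k}=\lambda_jF_{j,k}\chi'_{j,k}w_{j,k}.
\]
In the second part of the theorem, multiply $\tilde F_{j_1,k}$ also by $\beta^{-2^{-m}}$. The product of the $\lambda_j$ is one. Where the original integrand is non-zero, all $\chi'_{j,k}$ equal one and $\prod_jw_{j,k}=w_k$. So the integral in \eqref{weighted} is a constant multiple of the model form with entries $\tilde F_j$. By Theorem \ref{symm}, it suffices to verify \eqref{bdry} for these entries with $B\la\mu+\text{negligible}$.

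Ignore the power of $\beta$ for the moment. The function
\[
\bar F_{j,k}=\lambda_j\max(\chi'_{j,k},\chi'_{j,k+1})w_{j,k}
\]
dominates $\tilde F_{j,k}$ and $\tilde F_{j,k+1}$. Their difference is at most $b_{j,k}\bar F_{j,k}$, where
\[
b_{j,k}=|F_{j,k+1}-F_{j,k}|+|\chi'_{j,k+1}-\chi'_{j,k}|+\log(w_{j,k}/w_{j,k+1}),\qquad\sum_kb_{j,k}\la1 .
\]

In the second part of the theorem we replace the first term of $b_{j,k}$ by $|\chi_{j,k+1}-\chi_{j,k}|$ for $j\ne0$. All these majorants are then constant in the $y$-variables on dyadic intervals of generation $k+1$. If $F_{j_1}$ occurs in the folded product, we may retain one factor $|F_{j_1,k}|+|F_{j_1,k+1}|$ and average it over those intervals. This gains $C\beta$ and enlarges the cube $u+[0,1]^{2m}$ by a bounded amount. The gain cancels the at most $2^m$ factors $\beta^{-2^{-m}}$.

Fix a folding $\sigma$ with domain $I$, and a corner $j$ on which the difference falls. Call $\zeta=\Pi_jz$ the \emph{root} and put $p=A_{j^\sigma}^{-1}\zeta$. Taking the root as variable of integration, we see that this term of \eqref{bdry} is
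\begin{equation}\label{root}
\la\int\sup_k\max_{Q'}\E_{Q'}\prod_{j'\in\C}\bar F_{(j')^\sigma,k}(\Pi_{j'}z)\,d\zeta .
\end{equation}
The average is in the $m$ variables outside the root. The cube $Q'$ is dyadic of generation $k$ and lies within $C(1+|u|)2^{-k}$ of the corresponding components of $J_\sigma p$. Each variable of the folded product is a copy of some $x_i$ or $y_i$. There are three cases.

First, suppose $\sigma(i)=1$ for some $i\in R\cap I$. Then no frozen corner occurs, and \eqref{root} is $O(\lambda^{2^m})$, which is negligible.

Second, suppose the first case fails and, for some $i\in R$, the variable of index $i$ outside the root is a copy of $x_i$. Then some frozen corner has all its variables with index in $V\cup\{i\}$ outside the root. By \eqref{rare}, expression \eqref{root} is at most a polynomial times $\lambda^{-4^m}\eta=\eta^{1/2}$, which is negligible.

In the remaining case $I\cap R=\emptyset$ and the root contains $x_R$. The factors $\lambda_j$ cancel, and the integrand vanishes unless $p\in2Q$ for some $Q\in\mathcal B$. So \eqref{root} is at most $N^a\mu$ for some fixed $a$. This suffices if $|u|\ge DN^{2a}$, and we may assume that $|u|$ is polynomial. Only generations $k\ge k(Q)+G-1$ matter and the triples are disjoint. Hence all frozen corners use the weights of the same $Q$.

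Let $U_0$ be the set of $i\in V$ for which the root contains a copy of $x_i$; this copy equals $p_i$. Let $U_1$ be the set of $i\in V$ for which the variable outside the root is a copy $x_i'$ of $x_i$. Each copy of $f_e$ occurs in $2^{|V|-|e|}$ corners. So the product in \eqref{root} is at most
\[
\prod_{\emptyset\ne e\subseteq U_0}f_{e,k(Q)}(p_e)\prod_{\emptyset\ne e\subseteq U_1}g_{e,k}(x'_e),\qquad
g_{e,k}(x_e')=\prod_{e'\subseteq U_0\setminus e}f_{e\cup e',k}(x'_e,p_{e'}).
\]
The first product has average $\la1$ over $2Q$ by Lemma \ref{count}.

Fix $s$ and $\epsilon'>0$, and apply Lemma \ref{slice} on each cube of generation $k(Q)$ in $3Q$. For fixed $p_{U_0\setminus e}$, consider the dyadic cubes $Q''$ in the variables $x_e'$ with $\|g_{e,k(Q'')}\|_{s,Q''}>N^{\epsilon'}$. On average over $p_{U_0\setminus e}$, their union has negligible relative measure. The same is true of the union of their polynomial dilates. So, outside a set of $p$ of negligible relative measure, no such cube is a projection of a cube $Q'$ in \eqref{root}. By Lemma \ref{count}, the supremum of the averages of the second product is therefore a tame function of $p\in2Q$. It is also polynomially bounded. Thus $Q$ contributes $\la|Q|$, and \eqref{root} is $\la\mu$. This proves \eqref{weighted} and Theorem \ref{local}.

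\begin{lemma}[Counting]\label{count}
For $\mathbf s\in\{0,1,2,\dots\}^V$, take $s_i$ independent copies of $x_i$ on a cube $Q$. Let $\mathcal N_{\mathbf s}$ be the average of the product of $f_e$ over all $\emptyset\neq e\subseteq V$ and all choices of one copy for each $i\in e$. For each $\mathbf s$ and $\epsilon>0$ there is $s$ such that $\mathcal N_{\mathbf s}\le M^\epsilon$ whenever $M\ge1$, $0\le f_e\le M$ and $\|f_e\|_{s,Q}\le1$ for all $e$.
\end{lemma}

\begin{proof}
We induct on $|V|$. The induction hypothesis covers the case that some $s_i$ is zero. Integrating first in the copies of $x_i$ gives $\mathcal N_{\mathbf s}=\E WX^{s_i}$, where $W$ is the product of the factors with $i\notin e$. By H\"older's inequality,
\[
\mathcal N_{\mathbf s}\le(\E W)^{1-1/n}(\E WX^{ns_i})^{1/n},
\]
and $\E W$ is a count with $s_i=0$. Doing this for every $i$ gives $\mathcal N_{\mathbf s}\le M^{\epsilon/2}\mathcal N_{n\mathbf s}^{\,n^{-|V|}}$ if $s$ is large in terms of $n$. In $\mathcal N_{n\mathbf s}$ there are $O(n^{|V|-1})$ factors with $e\ne V$, which we bound by $M$. The rest has average at most one if $s\ge n\max s_i$. Now choose $n$ large.
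\end{proof}

\begin{lemma}[Slices]\label{slice}
Let $e\ne\emptyset$ and $U$ be disjoint subsets of $V$. Let $f_{e\cup e'}\ge1$, $e'\subseteq U$, be regular weights on $Q$, with product $g_k(x_e,x_U)$. Then $\sup_k\|g_k(\cdot,x_U)\|_{s,Q_k(x)}$ is a tame function of $x\in Q$ for each $s$.
\end{lemma}

\begin{proof}
Let $a_k(x)$ be the sum, over the given weights $f$ and all $l<k$, of $\sup_{Q_l(x)}(f_l-f_{l+1})$. It is polynomial. For an integer $n\ge0$, let $\tau(x)$ be the largest $k\le L$ with $a_k(x)<n+1$. The cubes $Q_{\tau(x)}(x)$ partition $Q$. Put
\[
Y(x)=\|g_{\tau(x)}(\cdot,x_U)\|_{s,Q_{\tau(x)}(x)}^{s^{|e|}}.
\]
Lemma \ref{count} on each cube of the partition gives $\E_QY\la1$.

If $\lfloor a_k(x)\rfloor=n$, then on $Q_k(x)$ we have $\tau\ge k$ and $f_k\le f_\tau+1\le2f_\tau$ for each weight. By convexity, $\|g_k(\cdot,x_U)\|_{s,Q_k(x)}^{s^{|e|}}$ is at most $C_s$ times the dyadic maximal function of $Y$ in the variables $x_e$. Apply the weak type $(1,1)$ bound and sum over $n$. The supremum in the lemma exceeds $N^\epsilon$ on a set of relative measure $O(N^{a-\epsilon s})$, with $a$ independent of $s$. Since grid norms increase with $s$, this measure is negligible.
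\end{proof}

For the last lemma, let $(\phi^\omega)$ be systems on $Q_0$ of uniformly polynomial size, indexed by a finite probability space. The \emph{mass} of a set of pairs $(\omega,Q)$ is $\E_\omega\E_{Q_0}\sum_Q1_Q\phi^\omega_{k(Q)}$, where the sum is over the cubes paired with $\omega$. The family passes the test \emph{almost always} if, for each choice of uniformly regular weights $f_e^{\omega,Q}$ and each $\epsilon>0$, the pairs with $\langle\phi^\omega,\prod_ef_e^{\omega,Q}\rangle_Q>N^\epsilon$ have negligible mass.

\begin{lemma}[Cleaning]\label{clean}
Suppose the family passes the test almost always. For each integer $a\ge1$ there are systems $\tilde\phi^\omega\le\phi^\omega$ with $\E_\omega\E_{Q_0}\sum_k(\phi_k^\omega-\tilde\phi_k^\omega)\le N^{-a}$ such that $\tilde\phi^\omega$ passes the test for every choice of $\omega=\omega(N)$. The same holds for the proper test.
\end{lemma}

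\begin{proof}
Call $(\omega,Q)$ $(n,s)$-bad if $\langle\phi^\omega,\prod_ef_e\rangle_Q>N^{1/n}$ for some weights of size at most $N^n$ with $\sup_{Q'}\|f_{e,k(Q')}\|_{s,Q'}\le1$. For each $n$ there are $s(n)$ and $N(n)$ such that the $(n,s(n))$-bad pairs have mass at most $N^{-n}$ for $N\ge N(n)$. Otherwise we could pick $N_1<N_2<\dots$ such that this fails for $s$ at $N_s$. The witnessing weights would be uniformly regular, contrary to the hypothesis.

Set $\tilde\phi^\omega_{k(Q)}=0$ on $Q$ if $(\omega,Q)$ is $(n,s(n))$-bad for some $n>a$ with $N(n)\le N$, and leave $\phi^\omega$ unchanged elsewhere. The loss is at most $\sum_{n>a}N^{-n}\le N^{-a}$. Given regular weights and a large $n$, divide the weights by a factor $\la1$ to make their $s(n)$-norms at most one. Then $\langle\tilde\phi^\omega,\prod_ef_e\rangle_Q\la N^{1/n}$ on each cube that was not changed. For an arbitrary cube, sum over its maximal unchanged subcubes.
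\end{proof}

\section{Proof of Theorem \ref{jn}}\label{S:jn}

We prove two statements together, by induction on $n=|V|\ge1$.
\begin{enumerate}
\item[(A$_n$)] If $\phi$ passes the test, then $\sum_k\phi_k$ is tame.
\item[(B$_n$)] If $\phi$ passes the proper test, then its tail is a regular weight.
\end{enumerate}
Statement (B$_1$) is immediate, since a grid norm in one variable is an average. We use freely that systems remain systems under restriction to subcubes, under fixing or averaging out variables, and under multiplication by polynomially bounded non-negative functions.

\subsection{Moments: (B$_n$) implies (A$_n$)}

Let $\Sigma^{(0)}=1$ and let $\Sigma^{(q)}$ be the tail of $\phi\Sigma^{(q-1)}$. If $\Sigma^{(q-1)}$ is regular, it may serve as $f_V$ in \eqref{test}. So $\phi\Sigma^{(q-1)}$ passes the proper test, and $\Sigma^{(q)}$ is regular by (B$_n$). Expanding the power and ordering the generations gives $\Sigma_k^q\le q!\,\Sigma_k^{(q)}$. Hence all moments of $\sum_k\phi_k$ are $\la1$.

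\subsection{Slicing: The test passes to slices}

Let $n\ge2$ and assume both statements for fewer variables. Write $V=U\cup\{n\}$ and $t=x_n$. Let $\phi$ pass the proper test.

For $\emptyset\ne e\subseteq U$, call a sequence $g_k(x_e,t)\ge0$ \emph{regular on slices} if it is polynomially bounded, decreases in $k$, and $t\mapsto\|g_{k(Q)}(\cdot,t)\|_{s,Q}$ is tame on $Q$, uniformly in $Q$, for every $s$. If $f_e$ and $f_{e\cup\{n\}}$ are regular weights, their product is regular on slices. Indeed, Lemma \ref{count} with $s$ copies of each variable in $e$ and one copy of $t$ bounds the $s^{|e|}$-th moment of the norm, and the norms increase with $s$.

Let $\mathcal K$ be a family of non-empty proper subsets of $U$ that is closed under passing to non-empty subsets. We claim that
\begin{equation}\label{convert}
\Big\langle\phi,\;f_{\{n\}}f_U\prod_{e\in\mathcal K}g_e\prod_{\substack{\emptyset\ne e\subsetneq U\\e\notin\mathcal K}}f_ef_{e\cup\{n\}}\Big\rangle_Q\la1
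\end{equation}
for every cube $Q$, all regular weights $f$ on $Q$, and all $g_e$ that are regular on slices.

For $\mathcal K=\emptyset$ this is the proper test. Suppose it holds for $\mathcal K$, and add a set $e_0$ whose non-empty proper subsets lie in $\mathcal K$. Multiply $\phi$ by the factors belonging to sets $e\subseteq U$ with $e\not\subseteq e_0$, and average over $x_{U\setminus e_0}$ in $Q$. The result is a system $\phi'$ in the variables $(x_{e_0},t)$.

This system passes the test. Indeed, the left-hand side of \eqref{test} for $\phi'$ on a cube $Q'$ is an average, over the subcubes of $Q$ that project onto $Q'$, of expressions \eqref{convert} for $\mathcal K$. In these expressions $g_e=f_ef_{e\cup\{n\}}$ for $e\subsetneq e_0$. Since $|e_0|+1<n$, the induction hypothesis shows that $\sum_k\phi_k'$ is tame.

All factors decrease in $k$. So the left-hand side of \eqref{convert} for $\mathcal K\cup\{e_0\}$ is at most
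\[
\E_Q\,W\sum_k\phi'_k,\qquad W=f_{\{n\},k(Q)}\prod_{\emptyset\ne e\subseteq e_0}g_{e,k(Q)} .
\]
By Lemma \ref{count} for fixed $t$, the average of the last product over $x_{e_0}$ is a tame function of $t$. Since $f_{\{n\},k(Q)}$ has average $\la1$ and all functions are polynomially bounded, we obtain $\E_QW\la1$ and then $\E_QW\sum_k\phi_k'\la1$. This proves the claim.

Now let $\mathcal K$ contain all non-empty proper subsets of $U$. Average over $x_U$ and apply (A$_1$) to the resulting system in $t$. We find that
\[
t\mapsto\Big\langle\phi(\cdot,t)f_U,\prod_{\emptyset\ne e\subsetneq U}g_e(\cdot,t)\Big\rangle_{Q_U}
\]
is tame on each cube $Q=Q_U\times Q_{\{n\}}$, uniformly in $Q$. The $g_e(\cdot,t)$ may be any uniformly regular weights on $Q_U$. Since $\sum_Q|Q|\sup_Q\phi_{k(Q)}$ is at most a polynomial times $|Q_0|$, we conclude:
\begin{equation}\label{slices}
\text{for regular $f_U$, the family $\phi(\cdot,t)f_U$ passes the proper test almost always.}
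\end{equation}

\subsection{Products: Bounds for slices imply (B$_n$)}

The hypothesis passes to subcubes, so it suffices to show $\|\Sigma_{k_0}\|_{s,Q_0}\la1$, where $k_0=k(Q_0)$. Let $t_1,t_2,\dots$ be independent and uniform on the last side of $Q_0$. Start from the constant weight $1$, and let $\Sigma^{t_1\dots t_q}$ be the tail of $\phi(\cdot,t_q)\Sigma^{t_1\dots t_{q-1}}$.

We claim that for every $q$ and $a$ there are uniformly regular weights $f^{t_1\dots t_q}\le\Sigma^{t_1\dots t_q}$ on $U$ with
\[
\E\sup_k\big(\Sigma_k^{t_1\dots t_q}-f_k^{t_1\dots t_q}\big)\le N^{-a},
\]
where the average is over $x_U$ and $t_1,\dots,t_q$. Take such weights for $q-1$ with a much larger $a$. By \eqref{slices}, the family $\phi(\cdot,t_q)f^{t_1\dots t_{q-1}}$ passes the proper test almost always. Apply Lemma \ref{clean} and then (B$_{n-1}$). The tails of the cleaned systems have the claimed properties.

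Ordering the generations, we see that $\prod_{q\le s}\Sigma_{k_0}(\cdot,t_q)$ is at most the sum of $\Sigma_{k_0}^{t_1\dots t_s}$ over all permutations of $t_1,\dots,t_s$. Also
\[
\|\Sigma_{k_0}\|_{s,Q_0}^{s^n}=\E_{t_1,\dots,t_s}\Big\|\prod_{q\le s}\Sigma_{k_0}(\cdot,t_q)\Big\|_{s,Q_0}^{s^{n-1}}.
\]
Replacing each $\Sigma^{t_1\dots t_s}$ by $f^{t_1\dots t_s}$ changes the resulting upper bound by $O(N^{a'-a})$, with $a'$ independent of $a$. Take $a=a'$. The triangle inequality and the regularity of the $f^{t_1\dots t_s}$ give (B$_n$).

\section{Proof of Theorem \ref{symm}}\label{S:symm}

We follow the scheme of \cite{DT} and \cite{DST}. Fix a folding $\sigma$ with domain $I$ and drop it from the notation for $\Phi$, $J$ and the bracket. Let $J_i^\tau$ be the row of $J$ belonging to $z_i^\tau$. Then $J_h^0=J_h^1$ for $h\in I$. Put $\Phi_t=\Phi_k$ for $2^{-k}\le t<2^{1-k}$. We have
\[
[\Phi,\kappa]_t=c_J\int_{\ker J^T}\widehat\Phi(\xi)\widehat\kappa(-t\xi)\,d\xi,
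\]
so only the restriction of $\widehat\kappa$ to $\ker J^T$ matters.

For $d\in(0,\infty)^m$ let
\[
\Gamma_d(u)=\prod_{i,\tau}d_i^{-1}e^{-\pi(u_i^\tau/d_i)^2},\qquad\Gamma_{d,i}=d_i^2\,\partial_i^0\partial_i^1\Gamma_d .
\]
For $h\in I$ define
\[
\mathcal E(\sigma,d,h)=\int_0^\infty[\Phi_t,\Gamma_{d,h}]_t\frac{dt}t .
\]
The integrals in $u_h^0$ and $u_h^1$ separate and coincide, so $\mathcal E(\sigma,d,h)\ge0$.

\begin{proposition}\label{energy}
Suppose that all $d_i$ with $i\notin I$ equal $d_*:=\max d$. Then for $h\in I$
\[
\mathcal E(\sigma,d,h)\lesssim B\,(1+1/\min d)^{2m}(1+d_*/D)^{1/2}.
\]
\end{proposition}

We use downward induction on $|I|$ and assume the proposition for larger domains. The first two steps also apply to $I=\emptyset$.

\subsection{Cauchy-Schwarz: One more fold}

Let $i\notin I$, let $d$ be arbitrary, and let $\varrho\ge\max d$. Let $\mu_t$ be measures on the subspace of the variables with index outside $I$, whose densities are bounded in modulus by the normalized Gaussian of width $\varrho$. We claim
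\begin{equation}\label{cs}
\int_0^\infty|[\Phi_t,\mu_t*\Gamma_{d,i}]_t|\frac{dt}t\lesssim B\,(1+1/\min d)^{2m}(1+\varrho/D)^{1/2}.
\end{equation}
Let $v$ be the variable of $\mu_t$, and replace $|\mu_t|$ by the Gaussian. For fixed $t$, $v$, $p$ and $u_l$, $l\ne i$, the integrals in $u_i^0$ and $u_i^1$ form a product $X_0X_1$. We apply the Cauchy-Schwarz inequality.

To estimate the integral of $X_\tau^2$, use the regularity of the $A_j$ to choose $q$ with $|q|\lesssim1$, $J_i^\tau q=1$ and $J_h^0q=0$ for $h\in I$. Substitute $p-tv_i^\tau q$ for $p$. The variables with index in $I\cup\{i\}$ now carry no shift. The others are displaced by $t(u_l^{\tau'}+v_l^{\tau'}-v_i^\tau J_l^{\tau'}q)$. The vectors in parentheses have a centered Gaussian law with covariance comparable to $\varrho^2$ times the identity. Its density is at most a constant times the Gaussian of width $C\varrho$.

Hence the integral of $X_\tau^2$ is $\lesssim\mathcal E(\sigma',d',i)$. Here $\sigma'$ extends $\sigma$ by $\sigma'(i)=\tau$, while $d'$ equals $d$ on $I\cup\{i\}$ and $C\varrho$ elsewhere. The induction hypothesis gives \eqref{cs}.

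\subsection{Expansion: A partition of unity on $\ker J^T$}

Let $\xi\in\ker J^T$ and let $\tilde\xi$ consist of its components with index outside $I$. For any corner $j$, the equation $J^T\xi=0$ can be solved for the sums $\xi_h^0+\xi_h^1$, $h\in I$, and the components $\xi_i^{j(i)}$, $i\notin I$, because $\Pi_jJ$ is regular. So these sums are linear functions of $\tilde\xi$ with bounded coefficients. Letting $j$ select the larger component of each pair, we also get
\[
|\tilde\xi|\lesssim\max_{i\notin I}\min(|\xi_i^0|,|\xi_i^1|).
\]
Let $\mathcal V$ be the space of all such $\tilde\xi$. For $i\notin I$, the functions
\[
\varphi_i(\zeta)=\zeta_i^0\zeta_i^1\Big(\sum_{l\notin I}(\zeta_l^0\zeta_l^1)^2+\operatorname{dist}(\zeta,\mathcal V)^4\Big)^{-1}
\]
are therefore homogeneous and smooth away from the origin, with bounds depending only on $m$ and $\Delta$. On $\mathcal V\setminus\{0\}$,
\begin{equation}\label{unity}
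\sum_{i\notin I}\zeta_i^0\zeta_i^1\varphi_i(\zeta)=1 .
\end{equation}

We will also use that a Schwartz function, dilated to scale $\varrho$ with its $L^1$ norm preserved, is a sum over $l\ge1$ of functions bounded by $C2^{-l}$ times the normalized Gaussian of width $2^l\varrho$.

\subsection{Telescoping: Completion of the induction}

Let $d$ be as in Proposition \ref{energy}. On $\ker J^T$ we have
\[
\sum_{i,\tau}d_i^2(\xi_i^\tau)^2=-2\sum_{h\in I}d_h^2\xi_h^0\xi_h^1+\mathfrak q(d_*\tilde\xi),
\]
where $\mathfrak q$ is a quadratic form with bounded coefficients. It is absent if $I=\{1,\dots,m\}$. Thus on $\ker J^T$
\begin{equation}\label{heat}
\sum_{h\in I}\widehat\Gamma_{d,h}(\xi)=-\pi\,\partial_t\widehat\Gamma_d(t\xi)\big|_{t=1}-2\pi^2\mathfrak q(d_*\tilde\xi)\widehat\Gamma_d(\xi).
\end{equation}
By the fundamental theorem of calculus, the first term on the right contributes $-\pi\sum_k[\Phi_{k+1}-\Phi_k,\Gamma_d]_{2^{-k}}$ to $\sum_h\mathcal E(\sigma,d,h)$. Bound $\Gamma_d$ by its supremum on each unit cube and use \eqref{bdry}. This gives the desired bound for the first term.

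Split the second term smoothly into the region $|d_*\tilde\xi|\gtrsim1$, indexed by $n=-1$, and the regions $|d_*\tilde\xi|\sim2^{-n}$, $n\ge0$. Let $d^n$ equal $d$ on $I$ and $2^nd_*$ elsewhere. With $\zeta=2^nd_*\tilde\xi$ we have
\[
\mathfrak q(d_*\tilde\xi)\widehat\Gamma_d=4^{-n}\mathfrak q(\zeta)e^{\pi(1-4^{-n})|\zeta|^2}\,\widehat\Gamma_{d^n}.
\]
Inserting \eqref{unity}, we can write the second term as
\[
\sum_{n\ge-1}\sum_{i\notin I}4^{-n}\widehat\mu_{n,i}(2^nd_*\tilde\xi)\,\widehat\Gamma_{d^n,i}(\xi),
\]
where the $\mu_{n,i}$ lie in a bounded set of Schwartz functions. Apply \eqref{cs} with $\varrho=2^{n+l}d_*$, $l\ge1$. The series $\sum_{n,l}4^{-n}2^{-l}2^{(n+l)/2}$ converges. So $\sum_h\mathcal E(\sigma,d,h)$ obeys the desired bound. By positivity so does each summand, which proves Proposition \ref{energy}.

Finally let $I=\emptyset$. Averaging over each interval $2^{-k}\le t<2^{1-k}$ gives
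\[
\Lambda=\frac1{\log2}\int_0^\infty[\Phi_t,\psi^t*\kappa^t]_t\frac{dt}t,
\]
where $\psi^t$ and $\kappa^t$ are dilates of $\psi$ and $\kappa_k$ by a factor between $1/2$ and $1$. Split $\widehat{\psi^t}$ into the regions $|\xi|\sim2^{-n}$ and insert \eqref{unity}. Since $\widehat\psi$ is a Schwartz function vanishing at the origin, on $\ker J^T$ we obtain
\[
\widehat{\psi^t}(\xi)=\sum_{n\in\Z}\sum_{i=1}^mc_n\,\widehat\mu^{\,t}_{n,i}(2^n\xi)\,\widehat\Gamma_{(2^n,\dots,2^n),i}(\xi),\qquad c_n=\min(2^{-n},2^{3mn}),
\]
again with a bounded set of Schwartz functions. The function $|\kappa^t|$ is at most a constant times the Gaussian of width $D$. So \eqref{cs} applies with $\varrho^2=D^2+4^{n+l}$ and gives
\[
|\Lambda|\lesssim B\sum_{n\in\Z}\sum_{l\ge1}c_n2^{-l}(1+2^{-n})^{2m}(1+2^{n+l})^{1/2}\lesssim B .
\]

\section{Proof of Theorem \ref{sharp}}\label{S:sharp}

Condition \eqref{holder} follows by dilating non-negative bump functions, with $K$ the Dirac mass. By linearity, \eqref{sbl} holds for all kernels $K_\eta(v)=(\eta\cdot v)|v|^{-m-1}$. Let $\chi:\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Let $L$ be large.

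Suppose $\Pi_j\Pi^T\eta=0$ for some $\eta\ne0$. Then $\eta\cdot\Pi z=\ell(\Pi_{\bar j}z)$ for a linear functional $\ell$, where $\bar j$ is the corner opposite to $j$. Let each function be a fixed non-negative bump equal to one near the origin, and multiply $F_{\bar j}$ by $\chi(L\ell)$. The norms stay bounded. The integrand with kernel $K_\eta$ is non-negative, and since $\Pi$ is surjective the form is at least
\[
c\int_{|v|\le c,\ \eta\cdot v\ge2/L}K_\eta(v)\,dv\gtrsim\log L .
\]
This is a contradiction, so all $\Pi_j\Pi^T$ are invertible.

Now suppose that \eqref{face} fails. By symmetry we may assume $\sum_{j(1)=0}1/p_j=1$, so that $p_j=\infty$ whenever $j(1)=1$. Write $\Pi(x,y)=P(y-Ax)$ and $v=y-Ax$, and choose $\eta$ with $\eta\cdot\Pi z=v_1$. Let $F_j$ be a non-negative bump equal to one on $[-1,1]\times[-L,L]^{m-1}$ if $j(1)=0$, and on $[-L,L]^m$ if $j(1)=1$. Let it be bounded by one and supported in the double of that box. Multiply the function at the corner $(1,0,\dots,0)$ by
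\[
\chi\Big(y_1-\sum_{i\ge2}A_{1i}x_i-2|A_{11}|\Big).
\]
The product of the norms is $O(L^{m-1})$. On the support of the integrand we have $v_1\ge1$, so the integrand is non-negative. All functions equal one when $|x_1|\le1$, $|x|\le cL$, $|v|\le cL$ and $v_1\ge C$. Hence the form is at least
\[
c\,L^{m-1}\int_{|v|\le cL,\ v_1\ge C}\frac{v_1}{|v|^{m+1}}\,dv\gtrsim L^{m-1}\log L .
\]
This contradicts \eqref{sbl} for large $L$.

\end{document}
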